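\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{Cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{Ex}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ddim}{Ddim}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\sk}{sk}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Br}{\mathrm{Bar}}
\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb Z}
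\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Sph}{\mathbb S}
\newcommand{\W}{\mathcal W}

\title{Diagonal dimension for cotangent bundles and group algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{diagonal dimension, wrapped Fukaya category, aspherical manifold, duality group, cyclotomic Frobenius}

\begin{document}

\begin{abstract}
Hanlon, Hicks and Lazarev asked for the diagonal dimension of the wrapped Fukaya category of $T^*M$. In characteristic zero, we prove that it equals $\dim M$ for every closed aspherical manifold $M$. More generally, let $M$ be a closed oriented $n$-manifold with $H_n(\pi_1M;\Z)$ finitely generated. We show that the diagonal dimension is $n$ exactly when $M$ is rationally essential. Every Lefschetz fibration on $T^*M$ then has at least $n+1$ critical values. We also prove that the diagonal dimension of the group algebra of a virtual duality group is its virtual cohomological dimension. The lower bounds come from the cyclotomic Frobenius at large primes.
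\end{abstract}

\maketitle

\section{Introduction}

The Rouquier dimension of a triangulated category counts the cones needed to build all of its objects from one generator \cite{Rou}. The diagonal dimension counts the cones needed to build the identity functor from functors of rank one \cite{BF,EL}. Both are minima over all generators. One good generator therefore gives an upper bound, while a lower bound has to deal with every generator at once.

A basic test case is the wrapped Fukaya category of the cotangent bundle of a closed manifold $M$. By Abouzaid \cite{Ab}, its perfect complexes are the perfect modules over the chains $C_*(\Omega M)$ on the based loop space. Hanlon, Hicks and Lazarev \cite[Question A]{HHL} asked for the two dimensions of this category. They bounded the diagonal dimension by the number of critical values of a Morse function minus one, and hence by $\dim M$; see also Bai and C\^ot\'e \cite{BC}. The value $\dim M$ is attained for tori, while spheres have diagonal dimension $1$. In the other direction, \cite{HHL} and Favero--Huang \cite{FH} bound the generation time of one particular generator, a cotangent fibre, from below by the cup length. The lower bounds we know of that apply to all generators, such as \cite[Corollary 1.17]{BC}, come from commutative algebra.

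In this paper we prove a lower bound for the diagonal dimension that depends only on how the homology of $M$ maps to the homology of a group. It applies to all generators, and it needs no commutativity, coherence or residual finiteness.

The paper is arranged as follows. Section~\ref{sec:prelim} collects background on diagonal dimension, loop spaces and topological Hochschild homology. The main results are proved in Section~\ref{sec:main}. Throughout, $\kk$ is a field of characteristic zero, and $\Ddim(X;\kk)$ is the diagonal dimension of $C_*(\Omega X;\kk)$. A closed oriented $n$-manifold is \emph{rationally essential} if its fundamental class has nonzero image in $H_n(\pi_1M;\Q)$.

\begin{introthm}[Theorem~\ref{thm:manifold} and Corollaries~\ref{cor:aspherical} and~\ref{cor:lef}]\label{thmA}
Let $M$ be a closed connected smooth manifold of dimension $n\ge1$.
\begin{enumerate}
\item If $M$ is aspherical, then $\Ddim(M;\kk)=n$.
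\item If $M$ is oriented and $H_n(\pi_1M;\Z)$ is finitely generated, then $\Ddim(M;\kk)=n$ if and only if $M$ is rationally essential.
\end{enumerate}
Whenever $\Ddim(M;\kk)=n$, every Lefschetz fibration on $T^*M$ has at least $n+1$ critical values.
\end{introthm}

Part (2) is a categorical counterpart of the theorem that a closed manifold has maximal Lusternik--Schnirelmann category exactly when it is essential \cite{Be,KR}. The lower bounds in Theorem~\ref{thmA} are instances of the next result. Homologically finite spaces are defined in Section~\ref{sub:loops}, and they include all finite connected complexes.

\begin{introthm}[Theorem~\ref{thm:lower}]\label{thmB}
Let $X$ be homologically finite, let $\Gamma$ be a group, and let $f\colon X\to B\Gamma$ be a map. Suppose that for infinitely many primes $p$ there is an $\F_p\Gamma$-module $D_p$ for which
\[
f_*\colon H_d(X;D_p)\to H_d(\Gamma;D_p)
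\]
is nonzero. Suppose also that each $D_p$ is the trivial module $\F_p$, or that $\cd\Gamma<\infty$. Then $\Ddim(X;\kk)\ge d$.
\end{introthm}

For $X=B\Gamma$ this gives a statement about ordinary rings.

\begin{introthm}[Theorem~\ref{thm:groups}]\label{thmC}
If $\Gamma$ is a group of type $FP$, then
\[
\limsup_{p\to\infty}\cd_{\F_p}\Gamma\;\le\;\Ddim(\kk\Gamma)\;\le\;\cd_\Q\Gamma .
\]
If $\Gamma$ is a virtual duality group of dimension $n$, then $\Ddim(\kk\Gamma)=n$.
\end{introthm}

Section~\ref{sec:ex} applies these results to three-manifolds, arithmetic groups and mapping class groups.

The proof of Theorem~\ref{thmB} has three steps.
\begin{itemize}
\item If the diagonal dimension is at most $m$, then for a suitable generator every Hochschild class is represented by a chain of length at most $m$.
\item The cyclotomic Frobenius $\varphi_p$ sends a multiple of such a class, of degree $d$, into a $p(d-m)$-connective part of topological Hochschild homology. This conclusion no longer mentions the generator.
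\item For a class coming from a group, the image under $\varphi_p$ can be detected in a degree that is bounded independently of $p$. Hence $d\le m$.
\end{itemize}
Using Frobenius at large primes to prove a statement in characteristic zero goes back to Deligne and Illusie \cite{DI}. For dg algebras it is due to Kaledin \cite{Ka}, and its formulation through topological Hochschild homology is due to Mathew \cite{Ma}. The comparison of connectivity with dimension in the last step follows the pattern of the Borsuk--Ulam theorem.

Our results answer only part of \cite[Question A]{HHL}. We do not determine the Rouquier dimension, we do not treat fields of positive characteristic, and for rationally inessential manifolds we obtain only bounds.

\subsection*{Conventions}
Complexes are graded homologically, and tensor products are derived. A dg algebra $A$ over $\Z$ is taken to be a complex of free abelian groups, and $A_K=A\otimes K$. We write $A^e=A\otimes A^{\mathrm{op}}$, and call $A$ \emph{smooth} if it is a perfect $A^e$-module. A spectrum is \emph{$a$-connective} if its homotopy groups vanish in degrees less than $a$. The sphere spectrum is $\Sph$, the cyclic group of order $p$ is $C_p\subset S^1$, and ``equivariant'' always means Borel equivariant.

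\section{Preliminaries}\label{sec:prelim}

\subsection{Diagonal dimension}

For an object $E$ of a triangulated category, let $\langle E\rangle_m$ consist of the direct summands of objects built from finite sums of shifts of $E$ with $m$ cones.

\begin{defn}[{\cite{BF,EL}}]
The \emph{diagonal dimension} $\Ddim(B)$ of a smooth dg algebra $B$ over a field is the least $m$ such that the bimodule $B$ lies in $\langle F\otimes G\rangle_m$ for some perfect left module $F$ and some perfect right module $G$.
\end{defn}

This number is a Morita invariant. In characteristic zero it does not depend on the field.

\begin{lemma}\label{lem:field}
If $B$ is a smooth dg algebra over $\Q$, then $\Ddim(B_\kk)=\Ddim(B)$.
\end{lemma}

\begin{proof}
Extension of scalars gives $\Ddim(B_\kk)\le\Ddim(B)$. Conversely, suppose that $B_\kk\in\langle F\otimes_\kk G\rangle_m$. This statement involves finitely many perfect modules and morphisms between them, so it holds over a finitely generated $\Q$-subalgebra of $\kk$. Specializing at a maximal ideal, we may assume that $\kk$ is a number field. Then $F$ and $G$ are perfect over $B$. The bimodule $B$ is a summand of $B_\kk$. Since $\kk/\Q$ is separable, $F\otimes_\kk G$ is a summand of $F\otimes_\Q G$. Hence $B\in\langle F\otimes_\Q G\rangle_m$.
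\end{proof}

Let $B$ be a dg algebra over $\Q$. Let $\Br(B)\to B$ be the unnormalized bar resolution, with terms $B^{\otimes(s+2)}[s]$ for $s\ge0$, and let $\Br_{\le m}(B)$ be the subcomplex of terms with $s\le m$. For a bimodule $N$, the Hochschild complex is $\HH(B;N)=N\otimes_{B^e}\Br(B)$.

\begin{defn}
A class in $\HH_*(B;N)$ has \emph{length at most $m$} if it comes from the homology of $N\otimes_{B^e}\Br_{\le m}(B)$.
\end{defn}

\begin{lemma}\label{lem:bar}
Let $B$ be smooth over $\Q$. Then $B\in\langle B\otimes B\rangle_m$ if and only if $\Br_{\le m}(B)\to B$ has a section in the derived category of bimodules. In that case every class in every $\HH_*(B;N)$ has length at most $m$.
\end{lemma}

\begin{proof}
Put $Q_s=\Br(B)/\Br_{\le s}(B)$, so that $Q_{-1}\simeq B$. The contracting homotopy $b\mapsto1\otimes b$ of the augmented bar complex raises $s$ by one. It therefore induces a null-homotopy of the map of complexes $Q_{s-1}\to Q_s$. So $B\to Q_m$ is a composite of $m+1$ bimodule maps, each of which is zero on homology. If $B\in\langle B\otimes B\rangle_m$, this composite vanishes by the ghost lemma \cite{Rou}, and a section exists.

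Conversely, a section makes the compact object $B$ a summand of an object built from free bimodules with $m$ cones. Then $B\in\langle B\otimes B\rangle_m$ by \cite[Proposition 2.2.4]{BV}. For the last assertion, tensor the section with $N$.
\end{proof}

\subsection{Chains on loop spaces}\label{sub:loops}

For a connected space $X$, let $A_X=C_*(\Omega X;\Z)$ be the chains on a group model of the based loop space. We call $X$ \emph{homologically finite} if the trivial module $\Z$ is perfect over $A_X$. Finite complexes have this property. So does $B\Gamma$ when $\Gamma$ has type $FP$, that is, when $\Z$ has a finite resolution by finitely generated projective $\Z\Gamma$-modules.

Modules over $A_X$ are local systems of complexes on $X$, and bimodules are local systems on $X\times X$. Let $\delta\colon X\to X\times X$ be the diagonal, and let $\delta_!$ be the left adjoint of $\delta^*$. The diagonal bimodule is $\delta_!\Z$, so
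\begin{equation}\label{eq:loc}
\HH(A_X;N)\simeq C_*(X;\delta^*N),\qquad \RHom_{A_X^e}(A_X,N)\simeq C^*(X;\delta^*N).
\end{equation}
The functor $\delta_!$ takes free modules to free bimodules. Hence $A_X$ is smooth when $X$ is homologically finite. If $X$ is a finite complex of dimension $n$, its skeleta filter the bimodule $A_X$ with layers that are finite sums of $A_X^e[s]$, for $0\le s\le n$. In particular $\Ddim(X;\kk)\le n$.

For $X=B\Gamma$ and an $\F_p\Gamma$-module $D$, the bimodule $\delta_!D$ is $D\otimes_{\F_p}\F_p\Gamma$. It is free over $\F_p\Gamma$ on each side.

\subsection{The cyclotomic Frobenius}

For an $\mathbb E_1$-ring $R$, the spectrum $\THH(R)$ has an $S^1$-action and natural maps
\[
\varphi_p\colon\THH(R)\to\THH(R)^{tC_p}
\]
to the Tate construction, one for each prime $p$ \cite{NS}. This structure is Morita invariant \cite{BM,NS}. If $R$ is a dg algebra over a commutative ring $\Lambda$, there is a natural equivariant map $\THH(R)\to\HH(R/\Lambda)$. For $\Lambda=\Z$ it is a rational equivalence. We need two further results.

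\begin{thm}[{\cite[Section IV.3]{NS}}]\label{thm:monoid}
For a monoid $\Gamma$ we have $\THH(\Sph[\Gamma])=\Sigma^\infty_+B^{\mathrm{cyc}}\Gamma$, and $\varphi_p$ is induced by the $p$-th power map $B^{\mathrm{cyc}}\Gamma\to(B^{\mathrm{cyc}}\Gamma)^{hC_p}$. If $\Gamma$ is a group, then $B^{\mathrm{cyc}}\Gamma$ is the free loop space $LB\Gamma$, and this map is precomposition with the $p$-fold cover of the circle.
\end{thm}

\begin{thm}[{\cite[Appendix A]{AMMN}, \cite[Proposition C.5.2]{HW}}]\label{thm:filtered}
Let $R^{\ge\bullet}$ be a $\Z$-filtered $\mathbb E_1$-ring with colimit $R$. Let $F^\bullet$ be its cyclic bar construction in filtered spectra. Then $F^\bullet$ is an $S^1$-equivariant filtration of $\THH(R)$, and there are maps $F^a\to(F^{pa})^{tC_p}$ compatible with $\varphi_p$.
\end{thm}

We apply this to the Whitehead filtration $\tau_{\ge\bullet}R$. It is a filtered $\mathbb E_1$-ring because $\tau_{\ge\bullet}$ is lax symmetric monoidal; see for example \cite[Section 2.1]{AR}.

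\section{Bounds for the diagonal dimension}\label{sec:main}

\subsection{Frobenius images of Hochschild classes}

The following proposition turns a bound on the diagonal dimension into a statement in which no generator appears.

\begin{proposition}\label{prop:key}
Let $A\to R$ be a map of dg algebras over $\Z$, where $A$ is smooth and $\Ddim(A_\Q)\le m$. Let $\xi\in\pi_d\THH(R)$ be a class whose image in $\HH_d(R_\Q)$ comes from $\HH_d(A_\Q;R_\Q)$. Then there is an integer $N\ge1$ with the following property. For every prime $p$, and every $C_p$-equivariant map $\varepsilon\colon\THH(R)\to Y$ such that $\pi_iY=0$ for all $i\ge p(d-m)$, we have
\[
N\cdot\varepsilon^{tC_p}(\varphi_p\xi)=0\quad\text{in }\pi_dY^{tC_p}.
\]
\end{proposition}

\begin{proof}
We first change the generator. Choose perfect modules $F$ and $G$ with $A_\Q\in\langle F\otimes G\rangle_m$. Every perfect $A_\Q$-module is a summand of a finite semifree module. Every finite semifree $A_\Q$-module is defined over $A$, as one sees by rescaling its generators one at a time. So there is a finite semifree right $A$-module $P$ such that $A$ is a summand of $P$, and such that $G$ and the dual of $F$ are summands of $P_\Q$. Put
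\[
A'=\End_A(P),\qquad R'=\End_R(P\otimes_AR).
\]
These are Morita equivalent to $A$ and $R$. The equivalences identify $\THH(R')$ with $\THH(R)$, compatibly with the circle actions and with all $\varphi_p$. They also identify the map $\HH(A';R')\to\HH(R')$ with $\HH(A;R)\to\HH(R)$. The bimodule $F\otimes G$ corresponds to a summand of $A'_\Q\otimes A'_\Q$.

We may therefore assume that $A_\Q\in\langle A_\Q\otimes A_\Q\rangle_m$. The map $\HH(A_\Q;R_\Q)\to\HH(R_\Q)$ does not increase length. So by Lemma~\ref{lem:bar}, the image $\xi_\Q$ of $\xi$ in $\HH_d(R_\Q)$ has length at most $m$.

Next let $F^\bullet$ be the filtration of $\THH(R)$ associated with $\tau_{\ge\bullet}R$. The spectrum $F^a$ is the realization of a simplicial spectrum with terms
\[
F^a_s=\colim_{a_0+\dots+a_s\ge a}\ \tau_{\ge a_0}R\otimes_\Sph\dots\otimes_\Sph\tau_{\ge a_s}R .
\]
Each term of this colimit is $a$-connective. Hence $F^a$ is $a$-connective. A complex of $\Q$-vector spaces is the sum of its shifted homology groups, so the K\"unneth formula gives
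\[
F^a_s\otimes\Q\simeq\tau_{\ge a}\bigl(R_\Q^{\otimes(s+1)}\bigr).
\]

Take $a=d-m$. Write $\sk_m$ for the $m$-skeleton of the semisimplicial realization. There is a cofibre sequence
\[
\sk_m(F^a_\bullet\otimes\Q)\longrightarrow\sk_m\bigl(R_\Q^{\otimes(\bullet+1)}\bigr)\longrightarrow\sk_m\bigl(\tau_{\le a-1}R_\Q^{\otimes(\bullet+1)}\bigr).
\]
The last term has homotopy only in degrees at most $a-1+m=d-1$. Since $\xi_\Q$ comes from $\pi_d$ of the middle term, it comes from $\pi_dF^{d-m}\otimes\Q$. Clearing denominators and torsion, we find $N\ge1$ such that $N\xi$ is the image of a class in $\pi_dF^{d-m}$. This $N$ does not depend on $p$.

By Theorem~\ref{thm:filtered}, the class $\varphi_p(N\xi)$ comes from $(F^{p(d-m)})^{tC_p}$. The composite
\[
F^{p(d-m)}\longrightarrow\THH(R)\xrightarrow{\ \varepsilon\ }Y
\]
has $p(d-m)$-connective source, and its target has no homotopy in degrees $\ge p(d-m)$. The space of all maps between these spectra is contractible, and so is its space of homotopy fixed points. The composite is therefore equivariantly null, and the proposition follows.
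\end{proof}

\subsection{Homology classes detected by a group}

\begin{thm}\label{thm:lower}
Let $X$ be homologically finite and let $f\colon X\to B\Gamma$ be a map. Suppose that for infinitely many primes $p$ there is an $\F_p\Gamma$-module $D_p$ such that $f_*\colon H_d(X;D_p)\to H_d(\Gamma;D_p)$ is nonzero. Assume one of the following:
\begin{enumerate}
\item each $D_p$ is the trivial module $\F_p$;
\item $\Gamma$ has finite cohomological dimension.
\end{enumerate}
Then $\Ddim(X;\kk)\ge d$.
\end{thm}

\begin{proof}
Write $A=A_X$ and $m=\Ddim(X;\kk)$. By Lemma~\ref{lem:field}, $m=\Ddim(A_\Q)$. Suppose that $m<d$. The map $f$ gives a map of dg algebras $A\to\Z\Gamma$.

\smallskip
\emph{Case (1).} The homology of $X$ is finitely generated, so $H_d(X;\F_p)=H_d(X;\Z)\otimes\F_p$ for large $p$. Hence some generator $x$ of $H_d(X;\Z)$ has nonzero image in $H_d(\Gamma;\F_p)$ for infinitely many $p$. After replacing $x$ by a multiple, we may assume that it is the Hurewicz image of a class $\hat x\in\pi_d\Sigma^\infty_+X$.

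Put $R=\Z\Gamma$. Let $\xi$ be the image of $\hat x$ under
\[
\Sigma^\infty_+X\xrightarrow{\ f\ }\Sigma^\infty_+B\Gamma\xrightarrow{\ c\ }\Sigma^\infty_+LB\Gamma=\THH(\Sph[\Gamma])\longrightarrow\THH(R),
\]
where $c$ is the inclusion of the constant loops. By \eqref{eq:loc}, the group $\HH_d(A_\Q;\Q\Gamma)$ is the homology of $X$ with coefficients in the conjugation module $\Q\Gamma$. The class $x$, with coefficients in $\Q\cdot1\subset\Q\Gamma$, maps to the image of $\xi$ in $\HH_d(\Q\Gamma)$. So Proposition~\ref{prop:key} applies and gives an integer $N$.

Choose a prime $p>d$ that does not divide $N$, and a class $u\in H^d(\Gamma;\F_p)$ with $\langle u,f_*x\rangle=1$. The map $c$ is equivariant for the trivial action on $B\Gamma$. Since $B\Gamma$ is aspherical, $c$ is an equivalence onto a component of $LB\Gamma$. Projection to this component gives an equivariant map
\[
\varepsilon\colon\THH(R)\longrightarrow\HH(\F_p\Gamma/\F_p)=\F_p\otimes\Sigma^\infty_+LB\Gamma\longrightarrow\F_p\otimes\Sigma^\infty_+B\Gamma\xrightarrow{\ u\ }\F_p[d],
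\]
where the action on the target is trivial.

By Theorem~\ref{thm:monoid}, the restriction of $\varphi_p$ to constant loops is induced by the canonical map $B\Gamma\to(B\Gamma)^{hC_p}$ for the trivial action. Therefore
\[
\varepsilon^{tC_p}(\varphi_p\xi)=\langle u,f_*x\rangle=1\quad\text{in}\quad\pi_d(\F_p[d])^{tC_p}=\hat H^0(C_p;\F_p)=\F_p .
\]
On the other hand, $d<p\le p(d-m)$. So Proposition~\ref{prop:key} gives $N=0$ in $\F_p$, a contradiction.

\smallskip
\emph{Case (2).} The modules $D_p$ now vary with $p$, so we start from a universal class. Let $L$ be a cofibrant model of the inverse dualizing bimodule $\RHom_{A^e}(A,A^e)$. Since $A$ is smooth,
\[
\HH(A;N)\simeq\RHom_{A^e}(L,N)
\]
naturally in the bimodule $N$. Let $x\in\HH_0(A;L)$ correspond to the identity of $L$. Then every class in $\HH_0(A;N)$ equals $g_*x$ for some bimodule map $g\colon L\to N$.

Let $R=T_A(L)$ be the tensor algebra, which is one of Keller's Calabi--Yau completions \cite{Ke}. We also write $x$ for the image of $x$ in $\HH_0(R/\Z)$. Since $\THH(R)\to\HH(R/\Z)$ is a rational equivalence, there are $N_0\ge1$ and $\xi\in\pi_0\THH(R)$ such that $\xi$ maps to $N_0x$. Apply Proposition~\ref{prop:key} to $\xi$, which has degree $0$, and let $N$ be the resulting integer.

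Choose a prime $p$ as in the statement, with $p>\cd\Gamma+1$ and $p\nmid NN_0$. Put $D=D_p$ and $B=\F_p\Gamma$. Choose $z\in H_d(X;D)$ with $f_*z\ne0$. The dual of $H_d(\Gamma;D)$ is $\Ext^d_B(D,\F_p)$, so there is a map $u\colon D[-d]\to\F_p$ with $\langle u,f_*z\rangle=1$.

Let $W$ be a cofibrant model of the $B$-bimodule $\delta_!D[-d]$. By \eqref{eq:loc} and the unit $D[-d]\to\delta^*W$, the class $z$ gives a class in $\HH_0(A;W)$. Write this class as $g_*x$ for a map $g\colon L\to W$. By adjunction, $u$ gives a map $h\colon W\to\F_p$ to the trivial bimodule. By construction,
\[
(hg)_*x=\langle u,f_*z\rangle=1\quad\text{in}\quad\HH_0(A;\F_p)=H_0(X;\F_p).
\]
The maps $g$ and $h$ extend to maps of dg algebras
\[
R=T_A(L)\longrightarrow S:=T_B(W)\longrightarrow\F_p[y].
\]
These maps preserve the weight grading by tensor degree, where $y$ has weight $1$ and homological degree $0$. Their composite sends $x$ to $y\in\HH_0(\F_p[y]/\F_p)$. The map $\pi_0\THH(\F_p[y])\to\HH_0(\F_p[y]/\F_p)=\F_p[y]$ is an isomorphism. Hence $\xi$ maps to $N_0y\in\pi_0\THH(\F_p[y])$.

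The weight grading splits $\HH(S/\F_p)$ equivariantly. Let $Y$ be the summand of weight $p$, and let
\[
\varepsilon\colon\THH(R)\longrightarrow\HH(S/\F_p)\longrightarrow Y
\]
be the resulting equivariant map. We bound the degrees of $Y$. The exact sequence $0\to S\otimes_BW\otimes_BS\to S\otimes_BS\to S\to0$ gives a cofibre sequence of complexes
\[
\HH(B;W^{\otimes_Bp})\longrightarrow\HH(B;W^{\otimes_Bp})\longrightarrow Y .
\]
Since $\delta_!D$ is free on each side, the homology of $W^{\otimes_Bp}$ is concentrated in degree $-dp$. By \eqref{eq:loc}, it follows that $\pi_iY=0$ for $i>\cd\Gamma+1-dp$. Moreover $\cd\Gamma+1-dp<-pm$, because $\cd\Gamma+1<p\le p(d-m)$. So Proposition~\ref{prop:key} gives
\begin{equation}\label{eq:vanish}
N\cdot\varepsilon^{tC_p}(\varphi_p\xi)=0 .
\end{equation}

We now compute the image of this class in $\pi_0\F_p^{tC_p}=\F_p$. Let $t\colon Y\to\F_p$ be the equivariant map that passes to the weight $p$ summand of $\HH(\F_p[y]/\F_p)$ and then sets $y=1$. By naturality of $\varphi_p$, the class $(t\varepsilon)^{tC_p}(\varphi_p\xi)$ is $N_0$ times the image of $\varphi_p(y)$.

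The class $y$ comes from a point of $B^{\mathrm{cyc}}\mathbb N$ of weight $1$. By Theorem~\ref{thm:monoid}, $\varphi_p(y)$ is represented by a homotopy fixed point in the component of weight $p$. Setting $y=1$ collapses this component to a point, so the image of $\varphi_p(y)$ is $1$. Thus \eqref{eq:vanish} gives $NN_0=0$ in $\F_p$, a contradiction.
\end{proof}

\subsection{Manifolds of maximal diagonal dimension}

The upper bound below is a bimodule form of Berstein's argument \cite{Be}.

\begin{proposition}\label{prop:upper}
Let $M$ be a closed connected oriented smooth manifold of dimension $n\ge1$. If $M$ is not rationally essential, then $\Ddim(M;\kk)\le n-1$.
\end{proposition}

\begin{proof}
We may take $\kk=\Q$. Put $\pi=\pi_1M$, $A=C_*(\Omega M;\Q)$ and $B=H_0(A)=\Q\pi$. Let $f\colon M\to B\pi$ be the classifying map. For $C=A$ or $C=B$, let
\[
c_C\colon C\longrightarrow Q(C):=\Br(C)/\Br_{\le n-1}(C)
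\]
be the canonical bimodule map. By Lemma~\ref{lem:bar}, it suffices to prove that $c_A=0$.

Both algebras are connective. So both $Q(A)$ and $Q(B)$ are $n$-connective, with $n$-th homology
\[
V=\operatorname{coker}\bigl(B^{\otimes(n+3)}\to B^{\otimes(n+2)}\bigr).
\]
Moreover $Q(B)\simeq V[n]$. The fibre of $Q(A)\to Q(B)$ is therefore $(n+1)$-connective. The bimodule $A$ is built from cells $A^e[s]$ with $s\le n$, so it has no nonzero maps to this fibre. Hence $c_A$ vanishes as soon as its composite with $Q(A)\to V[n]$ does.

Under \eqref{eq:loc}, this composite is $f^*c_B\in H^n(M;\delta^*V)$, where $c_B\in H^n(\pi;\delta^*V)$. Poincar\'e duality identifies $H^n(M;\delta^*V)$ with $H_0(M;\delta^*V)=H_0(\pi;\delta^*V)$. It sends $f^*c_B$ to $c_B\cap f_*[M]$. This class is zero, because $V$ is a $\Q$-vector space and $f_*[M]=0$ in $H_n(\pi;\Q)$.
\end{proof}

\begin{thm}\label{thm:manifold}
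Let $M$ be a closed connected oriented smooth manifold of dimension $n\ge1$, with $H_n(\pi_1M;\Z)$ finitely generated. The following are equivalent.
\begin{enumerate}
\item $\Ddim(M;\kk)=n$.
\item $M$ is rationally essential.
\end{enumerate}
\end{thm}

\begin{proof}
(1) $\Rightarrow$ (2): This is Proposition~\ref{prop:upper}.

(2) $\Rightarrow$ (1): The image of $[M]$ has infinite order in the finitely generated group $H_n(\pi_1M;\Z)$. It is therefore nonzero in $H_n(\pi_1M;\Z)\otimes\F_p\subset H_n(\pi_1M;\F_p)$ for all large $p$. Theorem~\ref{thm:lower}(1) gives $\Ddim(M;\kk)\ge n$. The opposite inequality was noted in Section~\ref{sub:loops}.
\end{proof}

\begin{Cor}\label{cor:aspherical}
If $M$ is a closed aspherical smooth $n$-manifold, orientable or not, then $\Ddim(M;\kk)=n$.
\end{Cor}

\begin{proof}
Apply Theorem~\ref{thm:lower}(2) to the identity of $M=B\pi_1M$, taking for $D_p$ the orientation module reduced modulo $p$.
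\end{proof}

We give the wrapped Fukaya category $\W(T^*M)$ the grading and orientation data for which $\Perf\W(T^*M)\simeq\Perf C_*(\Omega M;\kk)$ \cite{Ab}. Lefschetz fibrations on Weinstein domains are understood as in \cite{HHL}.

\begin{Cor}\label{cor:lef}
Every Lefschetz fibration on the Weinstein domain $T^*M$ has at least $\Ddim(M;\kk)+1$ critical values. In particular it has at least $n+1$ critical values if $M$ is a closed aspherical $n$-manifold.
\end{Cor}

\begin{proof}
By \cite[Theorem D]{HHL}, a Lefschetz fibration with $r$ critical values on a Weinstein domain $Z$ gives $\Ddim\W(Z)\le r-1$.
\end{proof}

\subsection{Group algebras}

A group $\Gamma$ of type $FP$ is a \emph{duality group} of dimension $n$ if $H^*(\Gamma;\Z\Gamma)$ is torsion-free and concentrated in degree $n$; see \cite[Section VIII.10]{Br}. A \emph{virtual duality group} is a group with such a subgroup of finite index.

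\begin{thm}\label{thm:groups}
If $\Gamma$ has type $FP$, then
\[
\limsup_{p\to\infty}\cd_{\F_p}\Gamma\le\Ddim(\kk\Gamma)\le\cd_\Q\Gamma .
\]
If $\Gamma$ is a virtual duality group of dimension $n$, then $\Ddim(\kk\Gamma)=n$.
\end{thm}

\begin{proof}
For the upper bound, apply $\delta_!$ to a resolution of $\Q$ of length $\cd_\Q\Gamma$ by finitely generated projective modules.

For the lower bound, let $d$ be the limit superior. The numbers $\cd_{\F_p}\Gamma$ are bounded, so $\cd_{\F_p}\Gamma=d$ for infinitely many $p$. For such $p$, the module $D_p=H^d(\Gamma;\F_p\Gamma)$ is nonzero. A resolution of $\F_p$ of length $d$ by finitely generated projective modules shows that
\[
H_d(\Gamma;D_p)\cong\Hom_\Gamma(D_p,D_p)\ne0 .
\]
Now apply Theorem~\ref{thm:lower}(2) to the identity of $B\Gamma$.

Suppose that $\Gamma$ is a duality group of dimension $n$. Then $\cd_\Q\Gamma\le\cd\Gamma=n$. For every $p$, the complex $\RHom_{\F_p\Gamma}(\F_p,\F_p\Gamma)$ has cohomology only in degree $n$, because $H^n(\Gamma;\Z\Gamma)$ is torsion-free. This complex is nonzero, since it is the dual of a nonzero perfect module. So $\cd_{\F_p}\Gamma=n$ for all $p$, and the two bounds agree.

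Finally, let $\Gamma'\subset\Gamma$ have finite index. Restriction and induction preserve perfect modules. The $\kk\Gamma'$-bimodule $\kk\Gamma'$ is a summand of $\kk\Gamma$. Since the index is invertible in $\kk$, the $\kk\Gamma$-bimodule $\kk\Gamma$ is a summand of $\kk\Gamma\otimes_{\kk\Gamma'}\kk\Gamma$. Hence $\Ddim(\kk\Gamma)=\Ddim(\kk\Gamma')$.
\end{proof}

\section{Some examples}\label{sec:ex}

\subsection{Manifolds}

\begin{Ex}
Let $M$ be a closed connected oriented three-manifold with prime summands $M_i$. Each $M_i$ is aspherical, is $S^1\times S^2$, or has finite fundamental group. The group $H_3(\pi_1M;\Z)=\bigoplus_iH_3(\pi_1M_i;\Z)$ is finitely generated, and the image of $[M]$ is the sum of the images of the classes $[M_i]$. By Theorem~\ref{thm:manifold}, $\Ddim(M;\kk)=3$ if and only if $M$ has an aspherical prime summand.

In particular, a hyperbolic homology three-sphere has diagonal dimension $3$, while $S^3$ has diagonal dimension $1$. The two manifolds have the same cohomology ring, so no bound in terms of cup length separates them.
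\end{Ex}

\begin{Ex}
Suppose that a closed oriented $n$-manifold $M$ has a map of nonzero degree to a closed oriented aspherical $n$-manifold $Z$. Theorem~\ref{thm:lower}(1), applied to this map, gives $\Ddim(M;\kk)=n$. This covers $M=Z\#M'$ for every closed oriented $n$-manifold $M'$.
\end{Ex}

\subsection{Groups}

\begin{Ex}
The following groups are virtual duality groups: $SL_r(\Z)$ by Borel and Serre \cite{BS}, the mapping class group $\mathrm{Mod}_g$ by Harer \cite{Ha}, and $\mathrm{Out}(F_r)$ by Bestvina and Feighn \cite{BeF}. For $r,g\ge2$, Theorem~\ref{thm:groups} gives
\[
\Ddim\kk[SL_r(\Z)]=\tfrac{r(r-1)}2,\qquad\Ddim\kk[\mathrm{Mod}_g]=4g-5,\qquad\Ddim\kk[\mathrm{Out}(F_r)]=2r-3 .
\]
\end{Ex}

\end{document}
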